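\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{yudovich}{Yudovich's Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Stability of 2D vortices in a straining flow]
{Stability of 2D steady vortices in a straining flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

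\begin{abstract}
We study the nonlinear stability of a steady planar vortex placed in a linear
flow with hyperbolic streamlines. For the elliptical vortices of Moore and
Saffman we give a complete answer: such a vortex is orbitally stable if and only
if an explicit inequality holds. In a pure strain the inequality says that the
aspect ratio is less than $2.890\ldots$. Stability holds for all time in the
whole plane, with no condition on the symmetry, sign, moments or support of the
perturbation. We also show that every bounded, compactly supported, radially
decreasing vortex gives rise to an orbitally stable set of steady vortices in a
weak strain. None of these vortices is a local extremum of the energy among its
rearrangements. The proofs combine a variational characterization that is valid
near the core with a one-sided estimate for the energy of the core.
\end{abstract}

\maketitle

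\section{Introduction}

\subsection{2D Euler equation in a linear flow and conserved quantities}

Let $A$ be a real trace-free $2\times2$ matrix. An ideal fluid that fills the
plane and approaches the linear flow $Ax$ at infinity obeys
\begin{equation}\label{euler}
\begin{cases}
\partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v=-\nabla P,\quad
\nabla\cdot\mathbf v=0, & x\in\R^2,\ t>0,\\
\mathbf v(t,x)-Ax\to0, & |x|\to\infty.
\end{cases}
\end{equation}
This is the standard local model for a vortex exposed to distant vortices or
walls. Put $\nabla^\perp=(\partial_2,-\partial_1)$. After a rotation of the axes,
\[
Ax=\nabla^\perp Q(x),\qquad Q(x)=\tfrac12(q_1x_1^2+q_2x_2^2).
\]
Throughout the paper the linear flow is \emph{hyperbolic}, that is,
\begin{equation}\label{hyp}
q_1q_2<0 .
\end{equation}
The eigenvalues of $A$ are then $\pm\gamma$ with $\gamma=\sqrt{-q_1q_2}$. The
irrotational case $q_1+q_2=0$ is called \emph{pure strain}.

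The linear flow has constant vorticity. We write $\omega$ for the vorticity of
$\mathbf v-Ax$, and set
\[
G(x)=-\frac1{2\pi}\log|x|,\qquad K=\nabla^\perp G .
\]
Then $\mathbf v=Ax+K*\omega$, and \eqref{euler} reduces to
\begin{equation}\label{ve}
\partial_t\omega+(Ax+K*\omega)\cdot\nabla\omega=0 .
\end{equation}
The field $Ax$ is divergence-free and globally Lipschitz, so the Lagrangian
proof of Yudovich's theorem \cite{Y,MP} carries over to \eqref{ve}.

\begin{yudovich}
Let $\omega_0\in L^1\cap L^\infty(\R^2)$. There is a unique global solution of
\eqref{ve} of the form $\omega(t)=\omega_0\circ X_t^{-1}$, where $X_t$ is the
flow of $Ax+K*\omega$. The maps $X_t$ are area-preserving homeomorphisms, the
field $K*\omega$ is bounded and continuous, and $t\mapsto\omega(t)$ is
continuous in $L^p$ for $1\le p<\infty$.
\end{yudovich}

In particular $\omega(t)$ is a rearrangement of $\omega_0$. For bounded $w$ with
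compact support, define
\[
\cG w=G*w,\qquad E(w)=\frac12\int w\,\cG w\,dx,\qquad H(w)=E(w)+\int Qw\,dx .
\]
The energy $H$ is conserved by compactly supported solutions. We call $w$
\emph{centered} if $\int xw\,dx=0$. If $w$ is centered and $\int w\,dx=m$, then
\begin{equation}\label{transl}
H(w(\cdot+z))=H(w)+mQ(z),\qquad z\in\R^2 .
\end{equation}
Finally, if $\omega$ solves \eqref{ve}, then so does $\omega(t,\cdot+e^{tA}z)$.

\subsection{Steady solutions and stability}

A bounded function $w$ with compact support is a steady solution of \eqref{ve}
when
\begin{equation}\label{steady}
\nabla\cdot\big(w\,\nabla^\perp(\cG w+Q)\big)=0
\end{equation}
in the sense of distributions. A translate of $w$ is carried along a trajectory
$e^{tA}z$, so stability can only hold modulo translations. We fix an exponent
$s\in(2,\infty)$ and write
\[
\|f\|=\|f\|_{L^1(\R^2)}+\|f\|_{L^s(\R^2)} .
\]

\begin{definition}\label{def}
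A set $\cM$ of steady solutions is \emph{orbitally stable} if
\[
\sup_{t\ge0}\ \inf_{w\in\cM,\ z\in\R^2}\|\omega(t,\cdot+z)-w\|\to0
\qquad\text{as}\qquad \inf_{w\in\cM}\|\omega_0-w\|\to0,
\]
where $\omega_0$ ranges over $L^1\cap L^\infty(\R^2)$. A single steady solution
$w$ is orbitally stable if $\{w\}$ is.
\end{definition}

Most nonlinear stability theorems for planar flows rest on the principle of
Kelvin and Arnol'd \cite{A} that extrema of conserved quantities are stable.
Burton \cite{B05} proved it for strict local maximizers of the energy on a
rearrangement class in a bounded domain. Wang \cite{W} treated the flows
generated by least energy solutions of the Lane--Emden equation, which violate
Arnol'd's conditions. He identified them as the maximizers of the energy on a
set defined by a transported quantity, proved compactness of maximizing
sequences, and reached general perturbations by means of Burton's
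``followers''. We build on that scheme here.

In unbounded domains the principle applies to circular patches \cite{WP,SV} and
to traveling pairs with nonnegative vorticity in a half-plane \cite{BNL,AC}.
Nycander \cite{N} studied the corresponding variational problem for a vortex in
a uniform shear of the same sign. For many other vortices, the relevant
functional can be increased by moving a little vorticity far away. The known
stability results then assume that the support of the solution stays confined.
This is the case for Kirchhoff's ellipses \cite{Wan,T}, for Kelvin waves
\cite{CJ}, and for von K\'arm\'an streets \cite{JQW}.

Recently, conservation laws have been supplemented by dynamical arguments for
the Lamb dipole. Abe, Jeong and Yao \cite{AJY} proved the stability of trains
of dipoles by following the particles that are shed. Abe, Choi, Jeong and Qin
\cite{ACJQ} removed the sign condition from the stability theorem for a single
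dipole.

\subsection{Moore--Saffman vortices}

Let
\[
D=\Big\{\frac{x_1^2}{a^2}+\frac{x_2^2}{b^2}<1\Big\},\qquad a>b>0,\qquad
k=\frac{a-b}{a+b}.
\]
We recall Kirchhoff's formulas (see \cite[Chapter 9]{S}):
\begin{align}
\cG\one_D(x)&=\text{const}-\frac{bx_1^2+ax_2^2}{2(a+b)},\qquad x\in\overline D,
\label{inside}\\
\partial_1\cG\one_D(x_1,0)&=-\frac{ab}{x_1+\sqrt{x_1^2-a^2+b^2}},\qquad x_1\ge a,
\label{axis}\\
E(\one_D)&=-\frac{|D|^2}{4\pi}\Big(\log\frac{a+b}2-\frac14\Big).\label{ED}
\end{align}
The patch $\one_D$ is steady exactly when $\cG\one_D+Q$ is constant on
$\partial D$. By \eqref{inside}, this means that for some $\kappa\in\R$,
\begin{equation}\label{qq}
q_1=\frac ba\Big(\frac{1+k}2-\kappa\Big),\qquad
q_2=\frac ab\Big(\frac{1-k}2-\kappa\Big).
\end{equation}
The number $\kappa$ is the angular frequency of the particles in $D$. Condition
\eqref{hyp} becomes
\begin{equation}\label{range}
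\frac{1-k}2<\kappa<\frac{1+k}2,
\end{equation}
and then $q_1>0>q_2$. We call $\one_D$ a \emph{Moore--Saffman vortex} when
\eqref{qq} and \eqref{range} hold. Up to a rotation, a reflection and a change
of the time unit, these are all the steady elliptical patches in hyperbolic
linear flows.

Moore and Saffman \cite{MS} introduced strained elliptical vortices in 1971 and
analyzed their linear stability; see also \cite{S,Dr}. The boundary wave of
order $n$ has squared frequency $\frac14[(2n\kappa-1)^2-k^{2n}]$. The order
$n=1$ corresponds to translations. In the range \eqref{range}, the squared
frequencies with $n\ge2$ are all positive if and only if
\begin{equation}\label{stab}
4\kappa>1+k^2 .
\end{equation}
Kida \cite{Ki} solved the nonlinear problem within the class of ellipses. Other
perturbations were studied numerically by Dritschel \cite{Dr}. The stripping of
filaments from a strained vortex is a well documented effect \cite{MLD}. We know
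of no proof of nonlinear stability beyond the class of ellipses. The following
remark explains the difficulty.

\begin{remark}\label{notmax}
Let $w\ge0$ be any nontrivial steady vortex, and say $q_1>0>q_2$. Move an
arbitrarily small part of $w$ to the neighborhoods of the points $(\pm L,0)$.
Then $H\to+\infty$ as $L\to\infty$. With the points $(0,\pm L)$ one gets
$H\to-\infty$. So $H$ is unbounded in both directions on every neighborhood of
$w$ in its rearrangement class. Moreover, confinement of the support is false in
general, since the linear flow carries distant vorticity to infinity at an
exponential rate.
\end{remark}

\subsection{Main results}

The first theorem shows that \eqref{stab} implies nonlinear stability.

\begin{theorem}\label{thm1}
A Moore--Saffman vortex that satisfies \eqref{stab} is orbitally stable. More
precisely, there are $\varepsilon_0,C>0$ with the following property. If
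$\omega_0\in L^1\cap L^\infty(\R^2)$ and
$\varepsilon:=\|\omega_0-\one_D\|\le\varepsilon_0$, then there is $z\in\R^2$
with $|z|\le C\varepsilon$ such that for all $t\ge0$,
\[
\|\omega(t,\cdot+e^{tA}z)-\one_D\|_{L^1}\le C\varepsilon^{1/2},\qquad
\int_{|x|>C}|\omega(t,x+e^{tA}z)|\,dx\le C\varepsilon .
\]
\end{theorem}

Thus, after one small translation of the initial datum, the solution stays near
the steady vortex itself for all time. The second estimate bounds the total
circulation that can be stripped away. The second theorem shows that
\eqref{stab} is sharp, including the borderline case.

\begin{theorem}\label{thm2}
A Moore--Saffman vortex with $4\kappa\le1+k^2$ is not orbitally stable.
\end{theorem}

In a pure strain, \eqref{qq} gives $\kappa=ab/(a^2+b^2)$. With $p=a/b+b/a$,
condition \eqref{stab} reads $p^2<2p+4$, that is, $p<1+\sqrt5$. This gives the
following statement.

\begin{corollary}
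In a pure strain, a Moore--Saffman vortex is orbitally stable if and only if
\[
\frac ab<\frac{1+\sqrt5+\sqrt{2+2\sqrt5}}2=2.890\ldots
\]
\end{corollary}

The third theorem concerns arbitrary monotone profiles. We write $B_r$ for the
open disk of radius $r$ about the origin.

\begin{theorem}\label{thm3}
Let $\omega^*$ be bounded, radial and nonincreasing, positive in $B_1$ and zero
outside $B_1$. Let $Q=\lambda Q_0$, where $Q_0$ is a fixed indefinite quadratic
form. Let $\cM_\lambda$ be the set of maximizers of $H$ among the centered
rearrangements of $\omega^*$ that vanish outside $B_3$. For all sufficiently
small $\lambda>0$, the set $\cM_\lambda$ is nonempty and compact in $L^1$,
consists of steady solutions, and is orbitally stable. Moreover
$\sup_{w\in\cM_\lambda}\|w-\omega^*\|\to0$ as $\lambda\to0$.
\end{theorem}

As in \cite{W}, we characterize the vortex as a maximizer of the energy and
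compare the solution with a follower. By Remark \ref{notmax}, the
characterization can only hold among vorticities supported near the core, and
the flow does not preserve this class. Two steps close the gap.

First, conservation of energy is replaced by a lower bound for the energy of the
core. A particle that starts in the core leaves a large box at most once, and it
does so at a place where the stream function is lower than on the core. Its
departure therefore has a favorable sign, and this gain dominates its whole later
influence on the core. Second, we put the vorticity that has left the core back
into the vacancies of the core. This raises the energy again and produces an
admissible competitor.

Almost monotone localized conservation laws are familiar from the work of
Martel, Merle and Tsai \cite{MMT}. The idea of integrating interaction errors
along the paths of the escaping particles is taken from \cite{AJY}. The second
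variation argument for patches is in the spirit of \cite{WP,Wan,T}. Hyperbolicity
is essential for us, and the proof does not cover simple shear or Kirchhoff's
rotating ellipses.

Section 2 contains the variational characterization of Moore--Saffman vortices.
Section 3 gives a general stability criterion. Theorems \ref{thm1} and
\ref{thm2} are proved in Section 4, and Theorem \ref{thm3} in Section 5.

\section{Variational characterization of Moore--Saffman vortices}

Let $\one_D$ be a Moore--Saffman vortex. Let $\Psi\in C^1(\R^2)$ be the function
$\cG\one_D+Q$ minus its value on $\partial D$. It is even in each variable. By
\eqref{inside} and \eqref{qq},
\begin{equation}\label{rho}
\Psi=-\kappa\rho\ \text{ in }\overline D,\qquad\text{where }\
\rho(x)=\frac{ab}2\Big(\frac{x_1^2}{a^2}+\frac{x_2^2}{b^2}-1\Big).
\end{equation}

The vertical sections of $D$ are symmetric intervals, $G$ is radially
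decreasing, and $q_2<0$. Hence $x_2\partial_2\Psi<0$ for $x_2\ne0$. By
\eqref{axis}, the function $\partial_1\Psi(x_1,0)$ increases strictly from
$-\kappa b$ to $+\infty$ on $[a,\infty)$. Let $x_*>a$ be its zero, and put
$\Sigma=\{|x_1|\le x_*\}$. These monotonicity properties give
\begin{equation}\label{geom}
\Psi<0\ \text{ in }\Sigma\setminus\overline D,\qquad
\Psi\le\Psi(x_*,0)<0\ \text{ on }\partial\Sigma,\qquad
\nabla\Psi\ne0\ \text{ outside }\Sigma .
\end{equation}
The goal of this section is the following proposition.

\begin{proposition}\label{prop1}
Assume \eqref{stab}, and let $V$ be a compact set with
$\overline D\subset V\subset\Sigma$. There is $c>0$ such that
\[
H(\one_D)-H(w)\ge c\|w-\one_D\|_{L^1}^2
\]
for every centered $w$ with $0\le w\le\one_V$, $\int w\,dx=|D|$ and
$\|w-\one_D\|_{L^1}\le c$.
\end{proposition}

We need two classical facts on the logarithmic energy \cite[Chapter I]{L}. They
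concern signed measures $\nu$ of finite energy supported in a fixed disk. If $L$
is large, then
\[
\|\nu\|_E=\Big(E(\nu)+\frac{\log L}{4\pi}\,\nu(\R^2)^2\Big)^{1/2}
\]
is a norm. If $\nu(\R^2)=0$, then
\begin{equation}\label{dual}
\sqrt2\,\|\nu\|_E=\sup\Big\{\int\phi\,d\nu:\ \phi\in C_c^\infty(\R^2),\
\|\nabla\phi\|_{L^2}\le1\Big\}.
\end{equation}
For $g\in L^\infty(0,2\pi)$, let $\nu_g$ be the image of $g\,d\vartheta$ under
the parametrization $\vartheta\mapsto(a\cos\vartheta,b\sin\vartheta)$ of
$\partial D$.

\begin{lemma}\label{fourier}
For real $g\in L^\infty(0,2\pi)$,
\[
\|\nu_g\|_E^2\le\frac{1+k^2}8\int g^2\,d\vartheta
+C\Big|\int g\,d\vartheta\Big|^2+C\Big|\int ge^{i\vartheta}\,d\vartheta\Big|^2 .
\]
\end{lemma}

\begin{proof}
In complex notation the parametrization is
$x(\vartheta)=\frac{a+b}2(e^{i\vartheta}+ke^{-i\vartheta})$. Therefore
\[
x(\vartheta)-x(\vartheta')=\frac{a+b}2\,(e^{i\vartheta}-e^{i\vartheta'})
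\big(1-ke^{-i(\vartheta+\vartheta')}\big),
\]
and
\[
-\log|x(\vartheta)-x(\vartheta')|=-\log\frac{a+b}2
+\sum_{n\ge1}\frac{\cos n(\vartheta-\vartheta')+k^n\cos n(\vartheta+\vartheta')}n .
\]
If $g=\alpha_0+\sum_{n\ge1}(\alpha_n\cos n\vartheta+\beta_n\sin n\vartheta)$,
we obtain
\[
\|\nu_g\|_E^2=\text{const}\cdot\alpha_0^2
+\frac\pi4\sum_{n\ge1}\frac{(1+k^n)\alpha_n^2+(1-k^n)\beta_n^2}n .
\]
For $n\ge2$ we have $(1+k^n)/n\le(1+k^2)/2$, and Parseval's identity completes
the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
Put $f=w-\one_D$. Then $\int f\,dx=0$ and $\int xf\,dx=0$. Also $f\le0$ in $D$
and $f\ge0$ outside $D$. By \eqref{rho} and \eqref{geom},
\begin{equation}\label{expand}
H(\one_D)-H(w)=I-\|f\|_E^2,\qquad I:=\int|\Psi||f|\,dx\le C\|f\|_{L^1}.
\end{equation}
We may assume $I\le1$. Near $\partial D$ we use the coordinates
$(\rho,\vartheta)$ given by
\[
x=\sqrt{1+2\rho/(ab)}\,(a\cos\vartheta,b\sin\vartheta),\qquad
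dx=d\rho\,d\vartheta .
\]
Let $\rho_0>0$ be small. Below, $C$ is independent of $\rho_0$, whereas $C_0$
may depend on it. Since $\Psi$ is $C^1$, \eqref{rho} shows that
\[
\kappa_0:=\inf_{0<|\rho|\le\rho_0}|\Psi|/|\rho|\to\kappa
\qquad\text{as }\rho_0\to0 .
\]
Write $f=f_1+f_2$ with $f_1=f\one_{\{|\rho|\le\rho_0\}}$.

On $V\cap\{|\rho|\ge\rho_0\}$ the function $|\Psi|$ is bounded below, so
$\|f_2\|_{L^1}\le C_0I$. Since $|f_2|\le1$, we have
$|\cG f_2|\le C\|f_2\|_{L^2}\le C\|f_2\|_{L^1}^{1/2}$ on $V$. Hence
\begin{equation}\label{f2}
\|f_2\|_E\le C_0I^{3/4}.
\end{equation}

Let $g_\pm(\vartheta)=\int_{\pm\rho>0}|f_1|\,d\rho$ and
$g=g_+-g_-=\int f_1\,d\rho$. Since $|f_1|\le1$,
\begin{equation}\label{bathtub}
\frac12\int g^2\,d\vartheta\le\frac12\int(g_+^2+g_-^2)\,d\vartheta
\le\iint|\rho||f_1|\,d\rho\,d\vartheta\le\frac I{\kappa_0}.
\end{equation}
In particular
\begin{equation}\label{L1}
\|f\|_{L^1}\le C_0I^{1/2}.
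\end{equation}
The two constraints on $f$ give $\int g\,d\vartheta=-\int f_2\,dx$ and, by the
last inequality in \eqref{bathtub},
\[
\int(a\cos\vartheta,b\sin\vartheta)\,g\,d\vartheta=\int xf_1\,dx+O(I)
=-\int xf_2\,dx+O(I).
\]
So Lemma \ref{fourier} and \eqref{bathtub} yield
\begin{equation}\label{nug}
\|\nu_g\|_E\le\Big(\frac{1+k^2}{4\kappa_0}\Big)^{1/2}I^{1/2}+C_0I .
\end{equation}

It remains to compare $f_1$ with $\nu_g$. Define
$F=\int_\rho^{\rho_0}f_1\,d\rho'$ for $0<\rho\le\rho_0$ and
$F=-\int_{-\rho_0}^\rho f_1\,d\rho'$ for $-\rho_0\le\rho<0$. Then $|F|\le\rho_0$
and $\iint|F|\le\iint|\rho||f_1|\le I/\kappa_0$. For $\phi\in C_c^\infty(\R^2)$,
\begin{align*}
\int\phi f_1\,dx-\int\phi\,d\nu_g
&=\iint\big(\phi(\rho,\vartheta)-\phi(0,\vartheta)\big)f_1\,d\rho\,d\vartheta\\
&=\iint F\,\partial_\rho\phi\,d\rho\,d\vartheta
\le C(\rho_0I)^{1/2}\|\nabla\phi\|_{L^2}.
\end{align*}
By \eqref{dual}, $\|f_1-\nu_g\|_E\le C(\rho_0I)^{1/2}$. Together with \eqref{f2}
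and \eqref{nug}, this gives
\[
\|f\|_E\le\Big[\Big(\frac{1+k^2}{4\kappa_0}\Big)^{1/2}+C\rho_0^{1/2}
+C_0I^{1/4}\Big]I^{1/2}.
\]
By \eqref{stab}, we can fix $\rho_0$ so that the first two terms in the bracket
add up to less than $1$. If $\|f\|_{L^1}$ is small, the whole bracket is then
bounded by a constant less than $1$. The proposition follows from
\eqref{expand} and \eqref{L1}.
\end{proof}

\section{A stability criterion}

Let $\ell_+$ and $\ell_-$ be linear forms of unit norm with
$\ell_\pm(Ax)=\pm\gamma\ell_\pm(x)$. Define the parallelograms
\[
\Pi_R=\{x:\ |\ell_+(x)|\le R,\ |\ell_-(x)|\le R\}.
\]
Let $\cR$ be the set of rearrangements of a bounded, nonnegative function with
compact support and integral $m>0$. Let $\cM\subset\cR$ be a nonempty set of
centered steady solutions that is compact in $L^1$ and on which $H$ has a
constant value $H_\cM$. Distances to $\cM$ are taken in $L^1$. By compactness,
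\[
\tau(r):=\sup\{\|w(\cdot+z)-w\|_{L^1}:\ w\in\cM,\ |z|\le r\}\to0
\qquad\text{as }r\to0 .
\]
An \emph{$\eta$-path} is a $C^1$ curve $y:[0,T]\to\R^2$ such that for each $t$
there is $w\in\cM$ with
\[
|\dot y(t)-Ay(t)-(K*w)(y(t))|\le\eta .
\]

\begin{proposition}\label{prop2}
Suppose that there are a bounded open set $N$, a number $h\in\R$, numbers
$c,\eta,R>0$, and a nondecreasing function $\sigma\ge0$ with $\sigma(0+)=0$,
such that the following conditions hold. Here $N_c$ is the $c$-neighborhood of
$N$, and $\Psi_w=\cG w+Q-h$.
\begin{itemize}
\item[(A1)] $N_c\subset\Pi_R$. For every $w\in\cM$, the $c$-neighborhood of
$\supp w$ lies in $N$, and $\Psi_w\ge c$ on $\supp w$.
\item[(A2)] If $v\in\cR$ is centered, vanishes outside $N_c$ and satisfies
$\dist(v,\cM)\le c$, then $H(v)\le H_\cM$ and
$\dist(v,\cM)\le\sigma(H_\cM-H(v))$.
\item[(A3)] Along every $\eta$-path,
$\pm\frac d{dt}|\ell_\pm(y)|\ge\frac\gamma2|\ell_\pm(y)|$ whenever
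$|\ell_\pm(y)|\ge R$.
\item[(A4)] If an $\eta$-path starts in $N$ and ends at a point
$y\in\Pi_{2R}\setminus N$, then $\Psi_w(y)\le-c$ for every $w\in\cM$.
\end{itemize}
Then $\cM$ is orbitally stable. More precisely, there are $\varepsilon_0,C>0$
with the following property. If $\omega_0\in L^1\cap L^\infty(\R^2)$, $w_0\in\cM$
and $\varepsilon:=\|\omega_0-w_0\|\le\varepsilon_0$, then there is $z$ with
$|z|\le C\varepsilon$ such that for all $t\ge0$,
\begin{align}
\dist\big(\omega(t,\cdot+e^{tA}z),\cM\big)
&\le\sigma(C\varepsilon)+\tau(C\varepsilon)+C\varepsilon,\label{concl1}\\
\int_{\R^2\setminus N_c}|\omega(t,x+e^{tA}z)|\,dx&\le C\varepsilon .\label{concl2}
\end{align}
\end{proposition}

The proof is a continuity argument with a small parameter $\delta$, and it is
split into three lemmas. We first choose $\delta$, and then take
$\varepsilon_0\le\delta$ small in terms of $\delta$. Constants $C$ do not depend
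on $\delta$, $t$, $w_0$ or $\omega_0$. The symbol $o(1)$ denotes a quantity that
tends to $0$ with $\delta$, uniformly in all other variables. We repeatedly use
the inequality
\begin{equation}\label{riesz}
\sup_{x}\int\frac{|f(y)|}{|x-y|}\,dy\le C\|f\|_{L^1}^{\alpha}\|f\|_{L^s}^{1-\alpha},
\qquad\alpha=\frac{s-2}{2s-2}.
\end{equation}
It follows by splitting the integral at a suitable radius and applying
H\"older's inequality. It also bounds $\cG f$ on $\Pi_{2R}$ when $f$ is
supported in $\Pi_{2R}$.

Let $\chi_0$ be smooth, even and nonincreasing on $[0,\infty)$, with $\chi_0=1$
on $[0,R]$ and $\chi_0=0$ on $[2R,\infty)$. Put
\[
\chi(y)=\chi_0(\ell_+(y))\,\chi_0(\ell_-(y)).
\]
The first lemma provides a frame in which the core is centered.

\begin{lemma}\label{frame}
There are $T\in(0,\infty]$ and a $C^1$ curve $Z:[0,T)\to\R^2$ with
$|Z(0)|\le C\varepsilon$ such that the following holds. The function
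$\tilde\omega(t,y)=\omega(t,y+Z(t))$ and the vector $\beta=\dot Z-AZ$ satisfy
\begin{equation}\label{mod}
\int y\chi\tilde\omega\,dy=0,\qquad
d(t):=\dist(\tilde\omega(t),\cM)<\delta,\qquad
|\beta|\le C\int_{\R^2\setminus N}|\tilde\omega|\,dy
\end{equation}
on $[0,T)$. If $T<\infty$, then $d(t)\to\delta$ as $t\to T$.
\end{lemma}

\begin{proof}
Let $\mathcal F(Z,f)=\int(x-Z)\chi(x-Z)f(x)\,dx$. By (A1),
$\mathcal F(Z,w)=-mZ$ for $w\in\cM$ and $|Z|<c$. Moreover,
$\mathcal F(\cdot,f)-\mathcal F(\cdot,w)$ has $C^1$ norm at most
$C\|f-w\|_{L^1}$. Hence $\mathcal F(\cdot,\omega_0)$ has a zero $Z(0)$ with
$|Z(0)|\le C\varepsilon$, and $d(0)\le\varepsilon+\tau(C\varepsilon)<\delta$.

The map $(t,Z)\mapsto\mathcal F(Z,\omega(t))$ is $C^1$. Its derivative in $Z$ at
$Z(t)$ is $-m\,\mathrm{Id}+O(\delta)$ as long as $d(t)\le\delta$. So the implicit
function theorem continues the zero to a maximal interval $[0,T)$ on which
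$d<\delta$.

The function $\tilde\omega$ is transported by the field
\begin{equation}\label{U}
U=Ay+K*\tilde\omega-\beta .
\end{equation}
We differentiate the first relation in \eqref{mod}. Using that relation again
and the oddness of $K$, we get
\[
\beta\int\chi\tilde\omega\,dy=-\int(1-\chi)\tilde\omega\,K*(\chi\tilde\omega)\,dy
+\int y\,\tilde\omega\,U\cdot\nabla\chi\,dy .
\]
By \eqref{riesz}, the right side is at most
$C(1+|\beta|)\int_{\R^2\setminus N}|\tilde\omega|$ in modulus. We also have
$\int_{\R^2\setminus N}|\tilde\omega|\le\delta$ and
$\int\chi\tilde\omega=m+O(\delta)$. This proves the bound on $\beta$.

If $T<\infty$, that bound shows that $Z$ and $d$ extend continuously to $T$.
Maximality then forces $d(T)=\delta$.
\end{proof}

We now introduce the follower of $w_0$ in the moving frame:
\[
\zeta(t,y)=w_0\big(X_t^{-1}(y+Z(t))\big).
\]
Since $X_t$ preserves area,
\begin{equation}\label{follow}
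\zeta(t)\in\cR,\qquad\|\tilde\omega(t)-\zeta(t)\|=\varepsilon .
\end{equation}
Define $\Phi(f)=H(f)-h\int f\,dy$, and let $\Phi_\cM=H_\cM-hm$. Note that
\begin{equation}\label{polar}
\Phi(f)-\Phi(f')=\int\Big(\cG\frac{f+f'}2+Q-h\Big)(f-f')\,dy .
\end{equation}
In particular, \eqref{riesz} and \eqref{follow} give
\begin{equation}\label{close}
|\Phi(\chi\tilde\omega)-\Phi(\chi\zeta)|\le C\varepsilon .
\end{equation}
The next lemma takes the place of conservation of energy.

\begin{lemma}\label{mono}
For all $t\in[0,T)$, we have
$\Phi(\chi\tilde\omega(t))\ge\Phi_\cM-C\varepsilon$.
\end{lemma}

\begin{proof}
By (A1), $\chi\zeta(0)=w_0(\cdot+Z(0))$. So \eqref{transl} and \eqref{close}
prove the claim at $t=0$.

\emph{Step 1: an identity.} Put $\psi=\cG(\chi\tilde\omega)+Q-h$. Then
\[
\frac d{dt}\Phi(\chi\tilde\omega)=\int\tilde\omega\,U\cdot\nabla(\chi\psi)\,dy .
\]
Indeed, if $G$ is replaced by a smooth even kernel, this follows by
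differentiating in Lagrangian variables. Let such kernels converge to $G$ in
$W^{1,1}_{\rm loc}$. Since $\tilde\omega$ is bounded, the corresponding
potentials converge in $C^1(\Pi_{2R})$, uniformly in time, and we may pass to
the limit.

By \eqref{U}, $U=\nabla^\perp\psi+K*((1-\chi)\tilde\omega)-\beta$. Moreover
$\int\chi\tilde\omega\,\nabla\psi\,dy=0$, because $\nabla G$ is odd, $\nabla Q$
is linear and $\chi\tilde\omega$ is centered. Therefore
\begin{equation}\label{identity}
\frac d{dt}\Phi(\chi\tilde\omega)
=\int\tilde\omega\,\big(\psi\,U\cdot\nabla\chi+(1-\chi)S\big)\,dy,
\end{equation}
where
\[
S(t,y)=\int K(y'-y)\cdot(\chi\tilde\omega\nabla\psi)(t,y')\,dy' .
\]

\emph{Step 2: the function $S$ is small.} Fix $t$, and choose $w\in\cM$ with
$\|\tilde\omega(t)-w\|_{L^1}\le\delta$. By \eqref{riesz},
\begin{equation}\label{psi}
\|\psi-\Psi_w\|_{C^1(\Pi_{2R})}=o(1).
\end{equation}
By \eqref{steady}, the field $w\nabla^\perp\Psi_w$ is divergence-free. It is
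bounded and has compact support, and $G\in W^{1,1}_{\rm loc}$. Hence, for every
$y$,
\[
\int K(y'-y)\cdot(w\nabla\Psi_w)(y')\,dy'
=-\int\nabla G(y'-y)\cdot(w\nabla^\perp\Psi_w)(y')\,dy'=0 .
\]
The difference $\chi\tilde\omega\nabla\psi-w\nabla\Psi_w$ is supported in
$\Pi_{2R}$, is bounded in $L^s$, and is $o(1)$ in $L^1$. We apply \eqref{riesz}
for $y\in\Pi_{3R}$ and use the decay of $K$ for the remaining $y$. This gives
\begin{equation}\label{S}
|S(t,y)|\le\frac{o(1)}{1+|y|}.
\end{equation}

\emph{Step 3: integration along particle paths.} For $x\in\R^2$, let
$y(t)=X_t(x)-Z(t)$, so that $\dot y=U(t,y)$. In Lagrangian variables,
\eqref{identity} becomes
\begin{equation}\label{lagr}
\Phi(\chi\tilde\omega(t))-\Phi(\chi\tilde\omega(0))=\int\omega_0(x)J_t(x)\,dx,
\end{equation}
where
\[
J_t(x)=\int_0^t\Big(\psi(t',y)\,\frac d{dt'}\chi(y)+(1-\chi(y))\,S(t',y)\Big)\,dt' .
\]
By \eqref{riesz}, \eqref{mod} and \eqref{U}, each $y$ is an $\eta$-path if
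$\delta$ is small. So (A3) shows that $\chi_0(\ell_+(y))$ is nonincreasing in
time and $\chi_0(\ell_-(y))$ is nondecreasing. Hence $\chi(y)$ has total
variation at most $2$.

Also by (A3), the times with $|\ell_+(y)|\ge R$ form a final interval, on which
$|\ell_+(y)|$ grows at an exponential rate of at least $\gamma/2$. The times with
$|\ell_-(y)|\ge R$ form an initial interval, on which $|\ell_-(y)|$ decays at
least at that rate. Consequently,
\begin{equation}\label{flush}
\int_0^T\frac{\one_{\{y(t)\notin\Pi_R\}}}{1+|y(t)|}\,dt\le\frac4{\gamma R}.
\end{equation}
Together with \eqref{psi} and \eqref{S}, these facts give
\begin{equation}\label{Jbound}
|J_t(x)|\le C\qquad\text{for all }x\in\R^2 .
\end{equation}

Now let $x\in\supp w_0$. Then $y(0)\in N$ by (A1). Thus $|\ell_-(y)|\le R$ at all
times, and $\chi(y)$ is nonincreasing with initial value $1$. Its derivative
vanishes unless $y\in\Pi_{2R}\setminus N$. At such times $\psi\le-c/2$, by (A4)
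and \eqref{psi}. Moreover $1-\chi(y(t'))\le1-\chi(y(t))$ for $t'\le t$. Hence
\eqref{S} and \eqref{flush} give
\begin{equation}\label{Jsign}
J_t(x)\ge\Big(\frac c2-o(1)\Big)\big(1-\chi(y(t))\big)\ge0
\qquad\text{for }x\in\supp w_0 .
\end{equation}
Finally, write $\omega_0=w_0+(\omega_0-w_0)$ in \eqref{lagr}. The first part
contributes a nonnegative amount by \eqref{Jsign}. The second contributes at
least $-C\varepsilon$ by \eqref{Jbound}.
\end{proof}

The last lemma constructs the competitor to which (A2) is applied.

\begin{lemma}\label{refill}
For each $t\in[0,T)$ there are $w'\in\cM$ and $z'\in\R^2$ with
$|z'|\le C\varepsilon$ such that
\[
\|\tilde\omega(t,\cdot+z')-w'\|_{L^1}\le\sigma(C\varepsilon)+C\varepsilon,
\qquad\int_{\R^2\setminus N}|\tilde\omega(t)|\,dy\le C\varepsilon .
\]
\end{lemma}

\begin{proof}
Fix $t$, and choose $w\in\cM$ with $\|\tilde\omega-w\|_{L^1}\le\delta$. Let
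\[
\zeta_{\rm out}=\zeta\one_{\R^2\setminus N},\qquad
\mu=\int\zeta_{\rm out}\,dy\le2\delta .
\]
The sets $\{w>0\}$ and $\{\zeta>0\}$ have the same finite measure, and
$\{w>0\}\subset N$. Hence
\[
|\{w>0\}\setminus\{\zeta>0\}|=|\{\zeta>0\}\setminus\{w>0\}|
\ge|\{\zeta_{\rm out}>0\}| .
\]
So there is a rearrangement $\zeta_{\rm in}$ of $\zeta_{\rm out}$ that vanishes
outside $\{w>0\}\setminus\{\zeta>0\}$. The function
\[
\hat\zeta=\zeta\one_N+\zeta_{\rm in}
\]
belongs to $\cR$, vanishes outside $N$, and satisfies
$\|\hat\zeta-\zeta\|_{L^1}\le2\mu$.

We apply \eqref{polar} to $\hat\zeta$ and $\chi\zeta$, whose difference is
$\zeta_{\rm in}-\chi\zeta_{\rm out}$. Both functions are within $C\delta$ of $w$
in $L^1$. Therefore
\[
\Phi(\hat\zeta)-\Phi(\chi\zeta)
=\int(\Psi_w+o(1))(\zeta_{\rm in}-\chi\zeta_{\rm out})\,dy .
\]
Where $\zeta_{\rm in}>0$, we have $\Psi_w\ge c$ by (A1). Each point where
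$\chi\zeta_{\rm out}>0$ lies in $\Pi_{2R}\setminus N$ and is the endpoint of an
$\eta$-path that starts in $N$. So $\Psi_w\le-c$ there, by (A4). The integral is
therefore at least $c\mu/2$. By \eqref{close} and Lemma \ref{mono},
\[
H(\hat\zeta)\ge H_\cM+\frac c2\mu-C\varepsilon .
\]

Let $z'=m^{-1}\int y\hat\zeta\,dy$ and $v=\hat\zeta(\cdot+z')$. Since
$\chi\tilde\omega$ is centered, $|z'|\le C(\mu+\varepsilon)$. By \eqref{transl},
for small $\delta$,
\[
H(v)=H(\hat\zeta)-mQ(z')\ge H_\cM+\frac c4\mu-C\varepsilon .
\]
The function $v\in\cR$ is centered and vanishes outside $N_c$, and
$\dist(v,\cM)\le C\delta+\tau(C\delta)\le c$. Now (A2) gives
$\mu\le C\varepsilon$ and $\dist(v,\cM)\le\sigma(C\varepsilon)$. Since
$\|\tilde\omega-\hat\zeta\|_{L^1}\le\varepsilon+2\mu$, both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
By Lemma \ref{refill},
$d(t)\le\sigma(C\varepsilon)+\tau(C\varepsilon)+C\varepsilon$ on $[0,T)$. This is
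less than $\delta/2$ if $\varepsilon_0$ is small, so $T=\infty$ by Lemma
\ref{frame}. The same two lemmas give $|\beta|\le C\varepsilon$. Define $z$ by
\[
\ell_-(z)=\ell_-(Z(0)),\qquad
\ell_+(z)=\ell_+(Z(0))+\int_0^\infty e^{-\gamma t}\ell_+(\beta(t))\,dt .
\]
Then $|z|\le C\varepsilon$. Since $\dot Z=AZ+\beta$,
\begin{align*}
\ell_-(Z(t)-e^{tA}z)&=\int_0^te^{-\gamma(t-t')}\ell_-(\beta(t'))\,dt',\\
\ell_+(Z(t)-e^{tA}z)&=-\int_t^\infty e^{-\gamma(t'-t)}\ell_+(\beta(t'))\,dt' .
\end{align*}
Thus $|Z(t)-e^{tA}z|\le C\varepsilon$ for all $t\ge0$, and Lemma \ref{refill}
yields \eqref{concl1} and \eqref{concl2}.

Finally, all elements of $\cR$ have the same $L^\infty$ norm. So \eqref{follow}
implies
\[
\|\tilde\omega-w\|_{L^s}\le\varepsilon
+C\big(\varepsilon+\|\tilde\omega-w\|_{L^1}\big)^{1/s},\qquad w\in\cM .
\]
Hence $\cM$ is orbitally stable in the sense of Definition \ref{def}.
\end{proof}

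\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

We keep the notation of Section 2 and take $\cM=\{\one_D\}$. An $\eta$-path is
then a curve with $|\dot y-\nabla^\perp\Psi(y)|\le\eta$. Define
\[
c_0=-\tfrac14\Psi(x_*,0)>0,\qquad N=\{x\in\Sigma:\ \Psi(x)>-2c_0\}.
\]
In $\Sigma$ we have $\Psi\to-\infty$ as $|x_2|\to\infty$. So, by \eqref{geom},
$N$ is a bounded open neighborhood of $\overline D$ whose closure lies in the
interior of $\Sigma$. Choose $R$ so large that
\[
N_1\subset\Pi_R,\qquad \gamma R\ge2\big(\|K*\one_D\|_{L^\infty}+1\big).
\]
Then (A3) holds for every $\eta\le1$.

The function $\Psi$ may be positive on parts of $\Pi_{2R}\setminus N$. The next
lemma shows that particles from the core cannot reach those parts.

\begin{lemma}\label{barrier}
Let $\eta$ be sufficiently small. If an $\eta$-path starts in $N$ and ends at
$y\in\Pi_{2R}\setminus N$, then $\Psi(y)\le-2c_0$.
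\end{lemma}

\begin{proof}
Consider an $\eta$-path that violates the claim. By (A3) it lies entirely in
$\Pi_{2R}$. Its endpoint is outside $\Sigma$, by the definition of $N$. So the
path crosses $\partial\Sigma$, where $\Psi\le-4c_0$. Let $t_0$ be the last time at
which $\Psi=-3c_0$ on the path, and let $t_1$ be the first later time at which
$\Psi=-2c_0$. During $[t_0,t_1]$ the path stays in the compact set
\[
Y=\{x\in\Pi_{2R}:\ |x_1|\ge x_*,\ -3c_0\le\Psi(x)\le-2c_0\},
\]
which is disjoint from $\Sigma$. Since $|\frac d{dt}\Psi(y(t))|\le C\eta$, we
have $t_1-t_0\ge c_0/(C\eta)$.

Suppose that this happens for a sequence $\eta\to0$. By the Arzel\`a--Ascoli
theorem, some trajectory of $\nabla^\perp\Psi$ stays in $Y$ for all positive
times. This field is smooth near $Y$ and has no zero in $Y$. By the
Poincar\'e--Bendixson theorem, $Y$ contains a periodic orbit. The orbit lies in
one of the two half-planes that form $\R^2\setminus\Sigma$, and it encloses a
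zero of $\nabla\Psi$ in that half-plane. This contradicts \eqref{geom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $h$ so that $\cG\one_D+Q-h=\Psi+c_0$. For small $c\le\min\{c_0,1\}$,
condition (A1) holds, and (A4) follows from Lemma \ref{barrier}. Apply
Proposition \ref{prop1} to a compact neighborhood $V\subset\Sigma$ of
$\overline N$. After decreasing $c$, this gives (A2) with
$\sigma(r)=Cr^{1/2}$. Since $\tau(r)\le Cr$ for an ellipse, the theorem follows
from Proposition \ref{prop2}.
\end{proof}

For the instability we use Kida's exact solutions \cite{Ki}.

\begin{proof}[Proof of Theorem \ref{thm2}]
The velocity inside an elliptical patch is linear, so a centered ellipse remains
a centered ellipse under \eqref{ve}. Let its semi-axes be
$\sqrt{ab}\,e^{\pm\xi}$ with $\xi>0$, and let $\mathbf e=(\cos\varphi,\sin\varphi)$
be the direction of its major axis. The ellipse $D$ corresponds to
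$(\xi,\varphi)=(\xi_0,0)$, where $e^{2\xi_0}=a/b$ and $\tanh\xi_0=k$.

The derivative $\dot\xi$ is the rate of strain along $\mathbf e$. By
\eqref{inside}, the patch itself does not contribute to it. Hence
\begin{equation}\label{xi}
\dot\xi=\mathbf e\cdot A\mathbf e=-\tfrac12(q_1-q_2)\sin2\varphi .
\end{equation}
By \eqref{ED}, the energy is a constant plus $|D|^2/(8\pi)$ times
\begin{equation}\label{kida}
f(\xi)-2(q_1-q_2)\sinh2\xi\,\sin^2\varphi,\qquad
f(\xi)=-2\log\cosh\xi+q_1e^{2\xi}+q_2e^{-2\xi}.
\end{equation}
Using \eqref{qq}, we compute
\[
f'(\xi_0)=0,\qquad f''(\xi_0)=2(1+k^2-4\kappa)\ge0,\qquad
f'''(\xi_0)=4k(3-k^2)>0 .
\]
So $f(\xi)>f(\xi_0)$ on an interval $(\xi_0,\xi_1]$. If $\xi_1$ is close to
$\xi_0$, the equation
\[
2(q_1-q_2)\sinh2\xi\,\sin^2\varphi=f(\xi)-f(\xi_0)
\]
defines an arc $\varphi=\varphi(\xi)\in(-\pi/4,0)$, $\xi_0<\xi\le\xi_1$, which
tends to $(\xi_0,0)$ as $\xi\to\xi_0$.

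The quantity \eqref{kida} is conserved. Hence a solution that starts on this arc
stays on it as long as $\xi_0<\xi\le\xi_1$. By \eqref{xi}, $\dot\xi$ is bounded
below by a positive constant on each compact part of the arc. So the solution
reaches $\xi=\xi_1$ in finite time. Its initial value can be taken arbitrarily
close to $\one_D$ in the norm $\|\cdot\|$. On the other hand, the ellipse with
parameters $(\xi_1,\varphi(\xi_1))$ has positive $L^1$ distance from the set of
translates of $D$.
\end{proof}

\section{General vorticity profiles}

We now prove Theorem \ref{thm3}. Since the steady states are no longer explicit,
the computation of Section 2 is replaced by a compactness argument, as in
\cite{B87,W}.

Let $\cR$ be the set of rearrangements of $\omega^*$, and let
$m=\int\omega^*\,dx$. Let $\cS$ be the set of elements of $\cR$ that vanish
outside $B_3$. For $w$ in the weak closure $\overline\cS$ of $\cS$ in $L^2(B_3)$,
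define
\[
z_w=\frac1m\int xw\,dx,\qquad \tilde H(w)=H(w)-mQ(z_w).
\]
By \eqref{transl}, $\tilde H$ is invariant under translations. It agrees with $H$
on centered functions.

\begin{lemma}\label{compact}
Let $\lambda\ge0$ be small. Every maximizing sequence for $\tilde H$ in $\cS$ has
a subsequence that converges in $L^2$ to a maximizer in $\cS$. Every maximizer
$w\in\cS$ satisfies
\begin{equation}\label{level}
\operatorname*{ess\,inf}_{\{w>0\}}\psi_w\ge
\operatorname*{ess\,sup}_{B_3\cap\{w=0\}}\psi_w,
\qquad\text{where }\ \psi_w=\cG w+Q(\cdot-z_w).
\end{equation}
\end{lemma}

\begin{proof}
The set $\overline\cS$ is weakly compact and $\tilde H$ is weakly continuous on
it. So $\tilde H$ has the same supremum on $\cS$ and on $\overline\cS$, and it
attains this value on $\overline\cS$. Let $w$ be any maximizer in $\overline\cS$.
For $v\in\overline\cS$ and $f=v-w$,
\[
\tilde H(v)-\tilde H(w)=\int\psi_wf\,dx+E(f)-\frac1mQ\Big(\int xf\,dx\Big).
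\]
By \eqref{dual}, $|\int xf\,dx|^2\le CE(f)$. For small $\lambda$, the last two
terms therefore add up to at least $E(f)/2$. This is positive unless $v=w$. It
follows that $w$ is the only maximizer of $v\mapsto\int\psi_wv\,dx$ on
$\overline\cS$.

A bounded linear functional attains its supremum on a class of rearrangements
\cite{B87}. Hence $w\in\cS$. If \eqref{level} failed, we could increase
$\int\psi_wv\,dx$ by moving part of $w$ into $B_3\cap\{w=0\}$.

Finally, a maximizing sequence in $\cS$ has a subsequence that converges weakly
to a maximizer in $\overline\cS$. The limit lies in $\cS$, so it has the same
$L^2$ norm as the terms of the sequence. Thus the convergence is strong.
\end{proof}

\begin{proposition}\label{prop3}
For small $\lambda>0$, the set $\cM_\lambda$ is the set of centered maximizers of
$\tilde H$ in $\cS$. It is nonempty and compact in $L^1$. Its elements are steady
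solutions that vanish outside $B_{5/4}$. Moreover
$\sup_{w\in\cM_\lambda}\|w-\omega^*\|\to0$ as $\lambda\to0$.
\end{proposition}

\begin{proof}
Let $\lambda_n\to0$, and let $w_n$ maximize $\tilde H$ in $\cS$ for
$\lambda=\lambda_n$. Then $(w_n)$ is a maximizing sequence for $E$. By Lemma
\ref{compact} with $\lambda=0$, a subsequence converges in $L^2$ to a maximizer
of $E$. By the strict Riesz rearrangement inequality \cite[Theorem 3.9]{LL}, the
limit is $\omega^*(\cdot-z)$ for some $z$ with $|z|\le2$. To apply that theorem,
one adds a constant to $G$ and modifies it outside $B_6$, so that it becomes
positive and strictly decreasing. Along the subsequence, $z_{w_n}\to z$ and
$\psi_{w_n}\to\cG\omega^*(\cdot-z)$ uniformly on $B_3$. Note that
\begin{equation}\label{radial}
\cG\omega^*\ge0\ \text{ in }B_1,\qquad
\cG\omega^*(x)=-\frac m{2\pi}\log|x|\ \text{ for }|x|\ge1 .
\end{equation}

The set $B_3\cap(z+B_{9/8})$ has measure larger than $\pi=|\{w_n>0\}|$. So $w_n$
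vanishes on a part of it of positive measure. By \eqref{level} and
\eqref{radial}, $w_n$ vanishes outside $z_{w_n}+B_{5/4}$ for large $n$.

The sequence was arbitrary. Hence, for small $\lambda$, the centered translate of
every maximizer vanishes outside $B_{5/4}$, and so is again a maximizer in $\cS$.
These translates tend to $\omega^*$ as $\lambda\to0$, uniformly in the maximizer.
The convergence holds in $\|\cdot\|$ because the functions are uniformly bounded.
This identifies $\cM_\lambda$, and its compactness follows from Lemma
\ref{compact}.

Let $w\in\cM_\lambda$ and $\phi\in C_c^\infty(\R^2)$. If $w$ is transported by the
flow of $\nabla^\perp\phi$, it stays in $\cS$ for short times of either sign.
Differentiating $\tilde H$ at time zero gives
$\int w\,\nabla^\perp\phi\cdot\nabla(\cG w+Q)\,dx=0$, which is \eqref{steady}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
In view of Proposition \ref{prop3}, it remains to check (A1)--(A4) for
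$\cM=\cM_\lambda$. The forms $\ell_\pm$ do not depend on $\lambda$, and $\gamma$
is proportional to $\lambda$. Take
\[
N=B_2,\qquad h=-\frac m{2\pi}\log\frac32,\qquad
R=\Big(\frac{4m}{\pi\gamma}\Big)^{1/2},\qquad\eta=\frac{\gamma R}4,
\]
and let $c=\min\{\frac12,\frac m{4\pi}\log\frac65\}$. For small $\lambda$ we have
$R\ge3$. As $\lambda\to0$, the functions $\Psi_w$ converge to $\cG\omega^*-h$,
uniformly on bounded sets and uniformly in $w\in\cM_\lambda$.

By \eqref{radial}, $\cG\omega^*-h\ge2c$ on $\overline{B_{5/4}}$. So (A1) holds
for small $\lambda$.

Condition (A2) holds with
\[
\sigma(r)=\sup\{\dist(v,\cM_\lambda):\ v\in\cS\text{ is centered and }
H(v)\ge H_\cM-r\}.
\]
Indeed, $N_c\subset B_3$, and $\sigma(0+)=0$ by Lemma \ref{compact}.

If $|\ell_\pm(y)|\ge R$, then $|y|\ge R$. Therefore
$|(K*w)(y)|\le m/(\pi R)=\gamma R/4$ for all $w\in\cM_\lambda$. This gives (A3).

Since $\lambda R^2$ does not depend on $\lambda$, neither does
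$C_1=\max_{\Pi_{2R}}|Q|$. Choose $L>3$ with
\[
-\frac m{2\pi}\log(L-2)+C_1-h\le-c .
\]
Then $\Psi_w\le-c$ on $\Pi_{2R}\setminus B_L$. On $B_L\setminus B_2$ we have
$\cG\omega^*-h\le-\frac m{2\pi}\log\frac43\le-2c$. So $\Psi_w\le-c$ there as well,
once $\lambda$ is small. Thus $\Psi_w\le-c$ on all of $\Pi_{2R}\setminus N$, which
implies (A4). Proposition \ref{prop2} now shows that $\cM_\lambda$ is orbitally
stable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} K. Abe and K. Choi, Stability of Lamb dipoles,
\emph{Arch. Ration. Mech. Anal.} 244 (2022), 877--917.

\bibitem{ACJQ} K. Abe, K. Choi, I.-J. Jeong and G. Qin, Lamb dipole stability
without sign condition, arXiv:2609.33578.

\bibitem{AJY} K. Abe, I.-J. Jeong and Y. Yao, Stability for multiple Lamb
dipoles, arXiv:2507.16474.

\bibitem{A} V. I. Arnol'd, Conditions for nonlinear stability of stationary plane
curvilinear flows of an ideal fluid, \emph{Soviet Math. Dokl.} 6 (1965), 773--777.

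\bibitem{B87} G. R. Burton, Rearrangements of functions, maximization of convex
functionals, and vortex rings, \emph{Math. Ann.} 276 (1987), 225--253.

\bibitem{B05} G. R. Burton, Global nonlinear stability for steady ideal fluid flow
in bounded planar domains, \emph{Arch. Ration. Mech. Anal.} 176 (2005), 149--163.

\bibitem{BNL} G. R. Burton, H. J. Nussenzveig Lopes and M. C. Lopes Filho,
Nonlinear stability for steady vortex pairs, \emph{Comm. Math. Phys.} 324 (2013),
445--463.

\bibitem{CJ} K. Choi and I.-J. Jeong, Stability and instability of Kelvin waves,
\emph{Calc. Var. Partial Differential Equations} 61 (2022), Paper No. 221.

\bibitem{Dr} D. G. Dritschel, The stability of elliptical vortices in an external
straining flow, \emph{J. Fluid Mech.} 210 (1990), 223--261.

\bibitem{JQW} I.-J. Jeong, G. Qin and K. Woo, A variational theory for von
K\'arm\'an vortex streets, arXiv:2611.26051.

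\bibitem{Ki} S. Kida, Motion of an elliptic vortex in a uniform shear flow,
\emph{J. Phys. Soc. Japan} 50 (1981), 3517--3520.

\bibitem{L} N. S. Landkof, \emph{Foundations of Modern Potential Theory},
Springer, 1972.

\bibitem{LL} E. H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., American
Mathematical Society, 2001.

\bibitem{MP} C. Marchioro and M. Pulvirenti, \emph{Mathematical Theory of
Incompressible Nonviscous Fluids}, Springer, 1994.

\bibitem{MLD} A. Mariotti, B. Legras and D. G. Dritschel, Vortex stripping and the
erosion of coherent structures in two-dimensional flows, \emph{Phys. Fluids} 6
(1994), 3954--3962.

\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, Stability and asymptotic
stability in the energy space of the sum of $N$ solitons for subcritical gKdV
equations, \emph{Comm. Math. Phys.} 231 (2002), 347--373.

\bibitem{MS} D. W. Moore and P. G. Saffman, Structure of a line vortex in an
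imposed strain, in \emph{Aircraft Wake Turbulence and Its Detection}, Plenum,
1971, 339--354.

\bibitem{N} J. Nycander, Existence and stability of stationary vortices in a
uniform shear flow, \emph{J. Fluid Mech.} 287 (1995), 119--132.

\bibitem{S} P. G. Saffman, \emph{Vortex Dynamics}, Cambridge University Press,
1992.

\bibitem{SV} T. C. Sideris and L. Vega, Stability in $L^1$ of circular vortex
patches, \emph{Proc. Amer. Math. Soc.} 137 (2009), 4199--4202.

\bibitem{T} Y. Tang, Nonlinear stability of vortex patches,
\emph{Trans. Amer. Math. Soc.} 304 (1987), 617--638.

\bibitem{Wan} Y.-H. Wan, The stability of rotating vortex patches,
\emph{Comm. Math. Phys.} 107 (1986), 1--20.

\bibitem{WP} Y.-H. Wan and M. Pulvirenti, Nonlinear stability of circular vortex
patches, \emph{Comm. Math. Phys.} 99 (1985), 435--450.

\bibitem{W} G. Wang, Stability of 2D steady Euler flows related to least energy
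solutions of the Lane--Emden equation, \emph{J. Differential Equations} 342
(2023), 596--621.

\bibitem{Y} V. I. Yudovich, Non-stationary flow of an ideal incompressible
liquid, \emph{USSR Comput. Math. Math. Phys.} 3 (1963), 1407--1456.

\end{thebibliography}

\end{document}
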